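\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathsf P}
\newcommand{\Jf}{\mathcal J_f}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\dH}{d_{\HH}}
\newcommand{\lec}{\preccurlyeq}
\newcommand{\e}{\varepsilon}
\newcommand{\op}[1]{\mathopen]#1\mathclose[}
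\newcommand{\lop}[1]{\mathopen]#1\mathclose]}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Wandering Fatou Components and Inseparable Periodic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine where Sullivan's No Wandering Domains Theorem fails over $\C_p$. We prove that a rational map with a wandering Fatou component has infinitely many attracting cycles and at least one repelling cycle. Conversely, the maps of a given degree with these two properties form an open set, in which the maps with a wandering Fatou component are dense. The same holds for polynomials. No assumption is made on the ramification or on the coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and let $f$ be a rational map of degree $d\ge2$ with coefficients in $\C_p$. It acts on the Berkovich projective line, which splits into the Julia set $\Jf$ and the Fatou set. A connected component of the Fatou set is \emph{wandering} if it is not preperiodic. Our subject is the set of maps that have such a component.

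Over the complex numbers this set is empty, by Sullivan's theorem~\cite{Su}. Over $\C_p$, Benedetto~\cite{Be00} excluded wandering components when the coefficients are algebraic over $\Q_p$ and the Julia set has no wild recurrent critical point. Trucco~\cite{Tr} excluded them for tame polynomials with arbitrary coefficients. In the opposite direction, Benedetto~\cite{Be02,Be06} found wandering components in the family $az^p+(1-a)z^{p+1}$, for a dense set of parameters with $|a|>1$. Fern\'andez~\cite{Fe} extended this to perturbations of that family, and Nopal-Coello~\cite{NC} gave quadratic rational examples for $p=2$. Rivera-Letelier~\cite{RLwild} observed that examples also occur near Misiurewicz bifurcations of wild critical points.

We give a dynamical condition that separates the two behaviors in the whole parameter space. The words \emph{attracting cycle}, \emph{repelling cycle} and \emph{critical point} will always refer to points of $\mathbb P^1(\C_p)$.

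\begin{introtheorem}\label{theo:main}
Let $\cR$ be the space of rational maps of degree $d\ge2$ over $\C_p$, or the space of polynomials of degree $d$. Let $\cW\subseteq\cR$ be the set of maps with a wandering Fatou component. Let $\cN\subseteq\cR$ be the set of maps with infinitely many attracting cycles and at least one repelling cycle. Then $\cN$ is open and
\[\cW\subseteq\cN\subseteq\overline{\cW}.\]
\end{introtheorem}

The first inclusion is a version of Sullivan's theorem that allows wild ramification.

\begin{introcorollary}\label{cor:nowandering}
If $f\in\C_p(z)$ has degree $\ge2$ and only finitely many attracting cycles, then every Fatou component of $f$ is preperiodic.
\end{introcorollary}

The second inclusion shows that Benedetto's examples are instances of a general phenomenon. It parallels the density of wandering domains in the Newhouse domains of surface diffeomorphisms~\cite{KS}. The set $\cN$ is empty for $d<p$ and nonempty for every $d>p$ (Remark~\ref{rem:degrees}). Theorem~\ref{theo:main} does not decide whether a given element of $\cN$ belongs to $\cW$.

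A type II periodic point of period $n$ is \emph{inseparable} if the tangent map of $f^n$ at that point is inseparable. Such points were introduced by Rivera-Letelier~\cite{RL05}. They exist exactly when there are infinitely many attracting cycles (Proposition~\ref{prop:attracting}). Each inclusion of Theorem~\ref{theo:main} rests on a statement about them. We write $\HH$ for the hyperbolic space of $\C_p$.

\begin{introtheorem}\label{theo:bounded}
Let $f\in\C_p(z)$ have degree $\ge2$ and no inseparable periodic point. Then the forward orbit of every point of $\Jf\cap\HH$ is bounded for the hyperbolic distance.
\end{introtheorem}

For tame polynomials, Trucco obtained an estimate of this kind~\cite[Proposition~7.1]{Tr} from the bounded degree of first entry maps, an idea from complex dynamics~\cite{QY}. We also use first entries, and we follow Trucco in passing from bounded orbits to the absence of wandering components by perturbing the coefficients. For a wild map, however, the first entry argument does not bound the degree. We control the wild part instead by the \emph{different} of $f$, summed along an orbit. A closing lemma bounds this sum.

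\begin{introtheorem}\label{theo:family}
Let $(f_t)$ be an analytic family of rational maps of degree $\ge2$, parametrized by a ball of $\C_p$ containing $0$. Suppose that $f_0$ has an inseparable periodic point. Suppose also that $f_0$ has a repelling cycle which meets no critical orbit, and whose multiplier has nonzero derivative at $t=0$. Then every neighborhood of $0$ contains a parameter $t$ such that $f_t$ has a wandering Fatou component.
\end{introtheorem}

As in~\cite{Be02}, the wandering orbit alternates long periods of contraction and of expansion, and the parameter is adjusted at each passage. This requires a transversality property, which in the known examples is checked by computation. We prove that it always holds (Proposition~\ref{prop:speed}), using Ax's lemma on Galois conjugates.

\subsection{Outline of the paper}
Section~\ref{sec:background} fixes notation and recalls standard facts. Section~\ref{sec:closing} contains the closing lemma, and Section~\ref{sec:orbits} the proof of Theorem~\ref{theo:bounded}. In Section~\ref{sec:repelling} we show that a map whose Julia set is unbounded has a repelling cycle. Theorem~\ref{theo:family} is proved in Section~\ref{sec:families}. In Section~\ref{sec:proof} we deduce Theorem~\ref{theo:main} and Corollary~\ref{cor:nowandering}.

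\section{Background}\label{sec:background}

General references for this section are~\cite{BR,Be19}.

\subsection{The Berkovich line}
Let $\PP$ be the Berkovich projective line over $\C_p$, with its weak topology. The points of $\mathbb P^1(\C_p)$ are called \emph{classical}, and they are dense in $\PP$. Their complement $\HH$ is complete for the hyperbolic distance $\dH$. Let $x_G$ be the Gauss point. The \emph{depth} of $x$ is $h(x)=\dH(x,x_G)$, with $h=+\infty$ at classical points.

We root $\PP$ at $x_G$. Thus $u\lec w$ means that $w\in[u,x_G]$, and $u\vee w$ is the least upper bound of $u$ and $w$. Put
\[\cB(w)=\{u\in\PP\mid u\lec w\}.\]
If $w\ne x_G$ is of type II or III, this is a closed ball of chordal radius $e^{-h(w)}$. The chordal metric is denoted by $\sigma$, and $D(z,r)$ is the closed chordal ball of classical points with center $z$ and radius $r$.

\subsection{The action of a rational map}
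Let $g$ be a nonconstant rational map. A \emph{path} is a finite concatenation of segments of $\HH$, and $|\gamma|$ denotes its length. Every segment of $\HH$ splits into finitely many pieces on which $g$ is injective and multiplies lengths by an integer $\mu\in[1,\deg g]$, the \emph{expansion factor}. A path can be lifted by $g$ starting from any preimage of its initial point.

An open ball that contains no preimage of $x_G$ is mapped onto an open ball that does not contain $x_G$.

The spherical derivative $\|g'\|$ is a continuous function on $\PP$. It satisfies the chain rule, vanishes only at critical points, and is bounded below outside any neighborhood of them. The map $g$ is Lipschitz for $\sigma$. Hence, in coordinates given by isometries of $\sigma$, it is a power series bounded by $1$ on all balls of some fixed radius. The Cauchy estimates then give the following fact.

\begin{lemma}\label{lemma:similarity}
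Let $(g_t)$ be an analytic family of rational maps of constant degree, and let $c>0$. There is $r_0\in\op{0,1}$ such that the following holds for all small $t$. If $z$ is classical and $\|g_0'\|(z)\ge c$, then $g_t$ maps $D(z,r_0)$ onto a ball by a similarity of ratio $\|g_0'\|(z)$.
\end{lemma}

\subsection{Julia and Fatou sets}\label{subsec:fatou}
Let $f$ have degree $d\ge2$. We use the following facts.
\begin{enumerate}
\item[(F1)] A classical point is in the Fatou set if and only if the iterates are equicontinuous near it. A classical periodic point is in $\Jf$ if and only if it is repelling. If $w\ne x_G$ and an iterate of $f$ maps $\cB(w)$ into itself, then every $u\prec w$ is in the Fatou set.
\item[(F2)] The closure of the backward orbit of $x_G$, or of a point of $\Jf$, contains $\Jf$.
\item[(F3)] A point of $\HH$ fixed by $f^n$ with local degree $\ge2$ is of type II and belongs to $\Jf$~\cite{RL03b}.
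\item[(F4)] A periodic Fatou component is attracting or indifferent. An indifferent component has finitely many boundary points, all of type II. An attracting component is an open ball, except for at most $d-1$ cycles of components~\cite{RL03a}.
\item[(F5)] All sufficiently large iterates of a wandering component are open balls~\cite[Chapter~11]{Be19}.
\end{enumerate}

\subsection{The different}
For $x\in\HH$ put
\begin{equation}\label{eq:different}
\delta_g(x)=h(x)-h(g(x))-\log\|g'\|(x).
\end{equation}
In an affine coordinate this reads
\begin{equation}\label{eq:affine}
\delta_g(x)=\log\diam g(x)-\log\diam x-\log|g'|(x).
\end{equation}
This is the additive form of the different of~\cite{CTT}; see also~\cite{FRL}. It is nonnegative, it vanishes for M\"obius maps, and
\[\delta_{g_1\circ g_2}=\delta_{g_1}\circ g_2+\delta_{g_2}.\]
At a type II point, $\delta_g>0$ if and only if the tangent map is inseparable. On a segment with expansion factor $\mu$, the dominant term of the Laurent series of $g$ gives $\delta_g\le-\log|\mu|$. In particular
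\begin{equation}\label{eq:wild}
\delta_g\le\log\deg g,\qquad\text{and}\qquad\mu\ge2\ \text{ wherever }\ \delta_g>0.
\end{equation}

\section{Inseparable Periodic Points}\label{sec:closing}

Throughout the rest of the paper $f$ has degree $d\ge2$, and $A=3d+1$.

\begin{proposition}[Closing lemma]\label{prop:closing}
If $f$ has no inseparable periodic point, then for all $x\in\HH$ and $n\ge1$,
\[\delta_{f^n}(x)\le2A\,\dH(x,f^n(x)).\]
\end{proposition}

The proof uses a Lipschitz estimate that is uniform in $n$.

\begin{lemma}\label{lemma:lipschitz}
If $\gamma$ is a path from $x$ to $x'$, then
\[|\delta_{f^n}(x)-\delta_{f^n}(x')|\le A\big(|f^n\circ\gamma|-|\gamma|\big).\]
\end{lemma}
\begin{proof}
The three terms of \eqref{eq:affine} for $f$ are Lipschitz with constants $d$, $1$ and $2d$. So $\delta_f$ is $A$-Lipschitz. By \eqref{eq:wild} it vanishes on the pieces of $\gamma$ with $\mu=1$, and the other pieces have total length at most $|f\circ\gamma|-|\gamma|$. This proves the case $n=1$. The general case follows by adding these estimates for $\gamma,f\circ\gamma,\dots,f^{n-1}\circ\gamma$.
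\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closing}]
Put $g=f^n$ and let $\gamma_0$ be the segment from $g(x)$ to $x$. Suppose that $\eta=\delta_g(x)-2A|\gamma_0|>0$. Let $\gamma_{k+1}$ be a lift of $\gamma_k$ by $g$ that starts at the endpoint of $\gamma_k$.

Assume that $|\gamma_i|\le2^{-i}|\gamma_0|$ for $i\le k$. By Lemma~\ref{lemma:lipschitz}, along $\gamma_1,\dots,\gamma_{k+1}$ we have
\[\delta_g\ge\delta_g(x)-A\sum_{i\le k}|\gamma_i|\ge\eta.\]
Then \eqref{eq:wild} gives $|\gamma_{k+1}|\le|\gamma_k|/2$, so the assumption holds for all $k$.

The endpoints of the $\gamma_k$ therefore converge in $\HH$ to a point $y$ with $g(y)=y$ and $\delta_g(y)\ge\eta$. Since $\delta_g>0$ on short segments issuing from $y$, the local degree of $g$ at $y$ is at least $2$. By (F3), $y$ is of type II. It is thus an inseparable periodic point.
\end{proof}

The next statement is due to Rivera-Letelier~\cite{RL03a,RL05}. We include the short argument.

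\begin{proposition}\label{prop:attracting}
The map $f$ has infinitely many attracting cycles if and only if it has an inseparable periodic point.
\end{proposition}
\begin{proof}
Suppose that an iterate $g$ of $f$ fixes $x_G$ with inseparable reduction $\bar g$. The fixed points of $\bar g^k$ are simple for every $k$, so $\bar g$ has infinitely many cycles. All but finitely many of them correspond to cycles of residue balls of $g$. Since $|g'|<1$ on these balls, each such cycle contains an attracting cycle.

Conversely, suppose that there are infinitely many attracting cycles. By (F4), one of them has an immediate basin made of open balls without critical points. Let $g$ be an iterate fixing one of these balls, with boundary point $y$. In a coordinate in which the ball is bounded, $|g'|$ is constant on it, and hence less than $1$. Then $g(y)=y$ and $\delta_g(y)>0$ by \eqref{eq:affine}. We conclude by Proposition~\ref{prop:closing}.
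\end{proof}

\section{Orbits in the Hyperbolic Space}\label{sec:orbits}

In this section we prove Theorem~\ref{theo:bounded}. We write $\delta=\delta_f$, and $z_j=f^j(z)$ for $z\in\PP$.

\subsection{Vertical segments}
Let $T$ be the convex hull of finitely many type II points, with $x_G\in T$. Denote by $\pi(u)$ the first point of $[u,x_G]$ that lies in $T$.

\begin{definition}
The tree $T$ is \emph{adapted} if it contains $f^{-1}(x_G)$ and if, for each critical point $c$, the function $\delta$ is constant on $\lop{c,\pi(c)}$. We denote this constant by $\delta_c$.
\end{definition}

On the points of $\lop{c,x_G}$ close to $c$ we have $\delta=-\log|\deg_cf|$. Hence every finite set of type II points lies in an adapted tree. Fix an adapted tree $T$, and let $\ell<+\infty$ be the total length of the tree $f(T)$. Let $N(w)$ be the number of critical points in $\cB(w)$, counted with multiplicity.

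\begin{lemma}\label{lemma:vertical}
For $u\notin T$ the following statements hold.
\begin{enumerate}
\item The map $f$ sends $\cB(u)$ onto $\cB(f(u))$, and it is an increasing bijection from $[u,\pi(u)]$ onto $[f(u),f(\pi(u))]$.
\item Along $\op{u,\pi(u)}$, oriented towards $x_G$, the slope of $\delta$ is $\mu-1-N$ outside a discrete set.
\item The function $\delta$ is nondecreasing along $\lop{u,\pi(u)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The component of $\PP\setminus T$ containing $u$ is an open ball with boundary $\pi(u)$, and it contains no preimage of $x_G$. In isometric coordinates, $f$ is given there by a power series bounded by $1$. This gives (1). The Newton polygons of $f$ and $f'$, together with \eqref{eq:affine}, give (2). The part of $\lop{u,\pi(u)}$ where $N>0$ lies in some $\lop{c,\pi(c)}$, where $\delta$ is constant. On the remaining part the slope is $\mu-1\ge0$. This gives (3).
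\end{proof}

We now pull back the segment $[z_n,x_G]$ along the orbit of $z$, keeping only the part that stays out of $T$.

\begin{definition}
Fix $z\in\PP$ and an integer $n\ge0$, called the \emph{horizon}. Put $\hat z_n=x_G$. For $j<n$, let $\hat z_j$ be the largest point of $[z_j,\pi(z_j)]$ such that $f(\hat z_j)\lec\hat z_{j+1}$. Define
\[I_j=\op{z_j,\hat z_j},\qquad E_{j+1}=\op{f(\hat z_j),\hat z_{j+1}},\]
\[\Sigma_n(z)=\sum_{j<n}\delta(\hat z_j),\qquad\Sigma(z)=\sup_n\Sigma_n(z).\]
\end{definition}

Thus $I_j$ is the set of points $w\in\op{z_j,x_G}$ such that $w,f(w),\dots,f^{n-j-1}(w)$ avoid $T$. Up to one point, $I_{j+1}$ is the union of $f(I_j)$ and of the segment $E_{j+1}$, which lies above $f(I_j)$.

\begin{lemma}\label{lemma:pieces}
If $z\in\Jf$, then $|E_1|+\dots+|E_n|\le\ell$.
\end{lemma}
\begin{proof}
If $E_{j+1}$ is nonempty then $\hat z_j=\pi(z_j)\in T$. Since $f(T)$ is connected and contains $x_G$, it contains $E_{j+1}$. So it suffices to show that the $E_j$ are pairwise disjoint.

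Suppose that $w\in E_i\cap E_j$ with $i<j$. Then $f^{j-i}(w)\in f(I_{j-1})$, so $f^{j-i}(w)\prec w$. By Lemma~\ref{lemma:vertical}, $f^{j-i}$ maps $\cB(w)$ into itself. Since $z_i\prec w$ and $z_i\in\Jf$, this contradicts (F1).
\end{proof}

\begin{proposition}\label{prop:sigma}
If $f$ has no inseparable periodic point and $x\in\Jf\cap\HH$, then $\Sigma(x)\le A(2h(x)+3\ell)$.
\end{proposition}
\begin{proof}
Fix a horizon $n$ and let $\tau_n$ be the constant path at $x_G$. For $j<n$, let $\tau_j$ be a lift, starting at $\hat x_j$, of the segment $[f(\hat x_j),\hat x_{j+1}]$ followed by $\tau_{j+1}$. The endpoints $y_j$ of these paths form an orbit with $y_n=x_G$. We have
\[|\tau_j|\le|f\circ\tau_j|=|E_{j+1}|+|\tau_{j+1}|.\]
By Lemma~\ref{lemma:pieces} it follows that $|\tau_0|\le\ell$, so $h(y_0)\le h(x)+\ell$. The closing lemma gives
\[\sum_{j<n}\delta(y_j)=\delta_{f^n}(y_0)\le2A(h(x)+\ell).\]
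On the other hand, Lemma~\ref{lemma:lipschitz} gives
\[\sum_{j<n}|\delta(\hat x_j)-\delta(y_j)|\le A\sum_{j<n}\big(|E_{j+1}|+|\tau_{j+1}|-|\tau_j|\big)\le A\ell.\qedhere\]
\end{proof}

\begin{lemma}\label{lemma:monotone}
If a classical point $z$ is in the closure of the forward orbit of $z'$, then $\Sigma(z)\le\Sigma(z')$. If $c$ is a critical point, then $\Sigma(c)=\delta_c+\Sigma(f(c))$.
\end{lemma}
\begin{proof}
For every point $u$ we have $\Sigma_{n+1}(u)=\delta(\hat u_0)+\Sigma_n(f(u))$, where $\hat u_0$ is taken for the horizon $n+1$. This proves the second assertion, and shows that $\Sigma$ does not increase along orbits. Given a horizon $n$, the points $u$ with $u\vee z\prec\hat z_0$ form a neighborhood of $z$, and they satisfy $\hat u_j=\hat z_j$ for all $j$. So $\Sigma_n$ is constant near $z$, and the first assertion follows.
\end{proof}

\subsection{Key Lemma}

\begin{lemma}\label{lemma:key}
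Suppose that $f$ has no inseparable periodic point, and let $x\in\Jf\cap\HH$. Then the closure of the forward orbit of $x$ contains no critical point.
\end{lemma}
\begin{proof}
Let $\cC$ be the set of critical points in this closure, that is, those $c$ for which $h(x_j\vee c)$ is unbounded. Choose an adapted tree $T$ such that
\begin{equation}\label{eq:T}
x_j\vee c\in T\quad\text{for all $j\ge0$ and all critical points $c\notin\cC$.}
\end{equation}

Suppose that $\cC$ is nonempty. By Proposition~\ref{prop:sigma} and Lemma~\ref{lemma:monotone}, $\Sigma$ is finite on $\cC$. Choose $c\in\cC$ with $\Sigma(c)$ maximal. If $c'\in\cC$ and $\delta_{c'}>0$, then $\Sigma(f(c'))<\Sigma(c)$, so $c$ is not in the closure of the orbit of $f(c')$. Hence there is $v_0\in\op{c,x_G}$ such that
\begin{equation}\label{eq:v0}
f^k(c')\notin\cB(v_0)\quad\text{for all $k\ge1$ and all $c'\in\cC$ with $\delta_{c'}>0$.}
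\end{equation}
Let $n_0$ be any time such that $v_1=x_{n_0}\vee c$ satisfies $v_1\prec v_0$. We will show that
\begin{equation}\label{eq:goal}
\dH(v_1,v_0)\le4^{d}\big(h(x)+\ell+2\Sigma(x)\big).
\end{equation}
Since the right-hand side does not depend on $n_0$, this contradicts $c\in\cC$.

\smallskip
\emph{Step 1: passages.} Let $v\in\op{v_1,v_0}$, and let $n\le n_0$ be such that $x_n\prec v$. Put $w_n=v$. Define $w_{n-1},w_{n-2},\dots$ by the conditions
\[w_j\in\op{x_j,\pi(x_j)},\qquad f(w_j)=w_{j+1},\qquad\delta(w_j)=0,\]
for as long as this is possible with $j\ge0$. Let $m$ be the last index reached. We call $(w_m,\dots,w_n)$ a \emph{chain}, and the interval $[m,n]$ a \emph{passage} for $v$. Every $v$ has a passage ending at $n_0$. Lemma~\ref{lemma:vertical} gives the following monotonicity property.
\begin{enumerate}
\item[(M)] If two chains, starting at indices $m$ and $m'$, satisfy $w_i\lec w_i'$ at a common index $i$, then $m\le m'$.
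\end{enumerate}

We claim that if $[m,n]$ is minimal for inclusion among the passages for $v$, then the balls $\cB(w_m),\dots,\cB(w_n)$ are pairwise disjoint. Let $i<j$. The relation $w_j\lec w_i$ is excluded by (F1), because $x_i\prec w_i$. Suppose that $w_i\prec w_j$. Then $x_{i+k}\prec w_{j+k}$ for $0\le k\le n-j$. So $v$ has a chain ending at $n'=n-(j-i)<n$, with $w'_{i+k}=w_{j+k}$. By (M) at the index $i$, its passage is strictly contained in $[m,n]$. This contradicts minimality and proves the claim.

\smallskip
\emph{Step 2: nested passages.} For fixed $n$, both the condition $x_n\prec v$ and the integer $m$ are monotone in $v$. So, after removing finitely many points, $\op{v_1,v_0}$ splits into open segments $S_1,\dots,S_r$ on each of which the set of passages is constant. We list them from $v_1$ to $v_0$.

Choose a minimal passage $[m_1,n_1]$ for $S_1$. Given $[m_k,n_k]$, property (M) shows that the passage for $S_{k+1}$ ending at $n_k$ is contained in $[m_k,n_k]$. Choose a minimal passage $[m_{k+1},n_{k+1}]$ for $S_{k+1}$ inside it. The chosen passages are nested, so they all contain $n_r$.

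Let $S_k'$ be the segment formed by the initial points $w_{m_k}$ of the chosen chains of the points of $S_k$. The iterate $f^{n_k-m_k}$ maps it onto $S_k$. The function $\delta$ vanishes on $f^i(S_k')$ for $0\le i<n_k-m_k$. There $\mu=1+N\le2^N$, by Lemma~\ref{lemma:vertical}. Since the balls of a chosen chain are disjoint, they contain at most $2d-2$ critical points in total. Hence
\begin{equation}\label{eq:degree}
|S_k|\le4^d|S_k'|.
\end{equation}

If $k<l$ and $m_k=m_l$, then $S_k'$ and $S_l'$ are disjoint. Indeed, a common point would be mapped to some $v'\in S_l$ at time $n_l$, and to some $v\in S_k$ at time $n_k\ge n_l$. Since $v\prec v'$, we would have $n_k>n_l$, and $f^{n_k-n_l}$ would map $\cB(v')$ into itself. This contradicts (F1), because $x_{n_l}\prec v'$.

\smallskip
\emph{Step 3: the total length.} Consider the segments $I_j$ and $E_j$ of $x$ for the single horizon $n_r$. Since $m_k\le n_r\le n_k$, we have $S_k'\subseteq I_{m_k}$. So the segments $S_k'$ with $m_k=0$ have total length at most $h(x)$.

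Let $m=m_k\ge1$. Suppose that a point of $S_k'$ has the form $f(u)$ with $u\in I_{m-1}$. Then $\delta(u)>0$, because the chain stops at $m$. Moreover $N(u)=0$. Indeed, a critical point $c'\in\cB(u)$ would belong to $\cC$ by \eqref{eq:T}. It would satisfy $\delta_{c'}=\delta(u)>0$ and $f^{n_k-m+1}(c')\in\cB(v_0)$, contradicting \eqref{eq:v0}.

Let $Z$ be the set of points of $I_{m-1}$ where $\delta>0$ and $N=0$. On $Z$ we have $\mu\ge2$, and $\delta$ has slope $\mu-1$. Therefore
\[|f(Z)|=\int_Z\mu\le2\int_Z(\mu-1)\le2\delta(\hat x_{m-1}).\]
So the segments $S_k'$ with $m_k=m$ have total length at most $|E_m|+2\delta(\hat x_{m-1})$. Summing over $m$ and using Lemma~\ref{lemma:pieces}, we obtain
\[\sum_k|S_k'|\le h(x)+\ell+2\Sigma(x).\]
Together with \eqref{eq:degree}, this gives \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:bounded}}
Let $x\in\Jf\cap\HH$. By Lemma~\ref{lemma:key}, there is an adapted tree containing $x_j\vee c$ for all $j$ and all critical points $c$. For any horizon $n$, we then have $N=0$ on $I_j$ for $j<n$. Lemma~\ref{lemma:vertical} gives $|f(I_j)|=|I_j|+\delta(\hat x_j)-\delta(x_j)$, and hence
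\[|I_{j+1}|\le|I_j|+\delta(\hat x_j)+|E_{j+1}|.\]
It follows that
\[h(x_n)=|I_n|\le h(x)+\Sigma(x)+\ell.\]
The right-hand side is finite by Proposition~\ref{prop:sigma}.\qed

\section{Repelling Cycles}\label{sec:repelling}

In this section $f$ is again an arbitrary map of degree $d\ge2$.

\begin{proposition}\label{prop:repelling}
If $h$ is unbounded on $\Jf$, then $f$ has a repelling cycle.
\end{proposition}

B\'ezivin~\cite{Bz} proved that if there is one repelling cycle, then the repelling periodic points are dense in the classical Julia set. So the proposition contains the case $\C_p$ of Hsia's repelling density conjecture~\cite{Hs}. That case was proved for $p>d$ in~\cite{FRL}, and for algebraic coefficients in~\cite{FNW}. We need it without these restrictions. The argument is in the spirit of the islands theorem~\cite{Be08}.

Below, $c$ and $C$ denote positive constants that do not depend on $n$.

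\begin{lemma}\label{lemma:large}
Suppose that $h$ is unbounded on $\Jf$. Then there are numbers $L_n\to+\infty$, classical points $z_n$ and integers $i_n\le n$ such that:
\begin{enumerate}
\item for $i\le n$, the map $f^i$ sends every open ball of radius $1/L_n$ into a residue ball;
\item $\|(f^{i_n})'\|(z_n)\ge cL_n^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:double}
\delta_f(w)>0\quad\text{implies}\quad h(f(w))\ge2h(w)-C.
\end{equation}
Fix an adapted tree $T$. The inequality holds on $T$, which is bounded. It holds on the segments joining the critical points to $T$, where $\mu\ge2$. If $w\notin T$ and $\delta_f(w)>0$, then $\delta_f$ has slope at least $1$ on the part of $[w,\pi(w)]$ where $N=0$. By \eqref{eq:wild}, that part has length at most $\log d$. So $w$ is at bounded distance from one of the previous sets, and \eqref{eq:double} follows.

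Let $H$ be the maximum of $h$ on $\bigcup_{j\le n}f^{-j}(x_G)$, and put $L_n=e^H$. Then (1) holds. The sets $\{h>R\}$ are open, so $L_n\to+\infty$ by (F2).

Take $x$ and $j\le n$ with $h(x)=H$ and $f^j(x)=x_G$. Let $i$ be the least index such that $i=j$ or $\delta_f(f^i(x))>0$. By \eqref{eq:double} and the maximality of $H$, we have $h(f^i(x))\le(H+C)/2$. Since $\delta_{f^i}(x)=0$, formula \eqref{eq:different} gives $\|(f^i)'\|(x)\ge e^{(H-C)/2}$. Put $i_n=i$ and take for $z_n$ a classical point close to $x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:repelling}]
Fix $k$ with $q=d^k\ge16$, and let $Z$ be the set of critical values of $f^k$.

Suppose that a subsequence of $(z_n)$ converges to some $v\in Z$. The derivatives of the iterates are unbounded near $v$, so $v\in\Jf$. If $v$ is preperiodic, it lands on a repelling cycle and we are done. Otherwise $f^a(v)\notin Z$ for some $a$. We then replace $z_n$ by $f^a(z_n)$ and $i_n$ by $i_n-a$, which only changes the constant $c$. So, along a subsequence, we may assume that $\sigma(z_n,Z)$ is bounded below.

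By Lemma~\ref{lemma:similarity}, there is $r\in|\C_p^\times|$, with $r<1$ and independent of $n$, such that $f^k$ has $q$ inverse branches $\phi_1,\dots,\phi_q$ on $D(z_n,r)$. We may take their images to be balls of radius less than $1$ at mutual distance at least $r$, and their derivatives to be bounded by $C$.

Fix a large $n$ and write $g=f^{i_n}$ and $L=L_n$. After conjugating by an isometry, $D(z_n,r)$ and the images of the $\phi_i$ lie in the closed unit ball of $\C_p$. On the Berkovich closure $\cB$ of $D(z_n,r)$, consider
\[\Phi=\frac{(g')^q}{\prod_i(g-\phi_i)^2},\qquad\sigma_i=\frac{|g-\phi_i|}{\max\{1,|g|\}}.\]
Then $|\Phi|=\|g'\|^q/\prod_i\sigma_i^2$. At each point, at most one $\sigma_i$ is less than $r$. The function $\Phi$ has no pole on the compact set
\[Y=\{y\in\cB\mid\sigma_i(y)\ge L^{-2}\text{ for all }i\},\]
and $\|g'\|^q\le|\Phi|\le CL^4\|g'\|^q$ on $Y$.

We claim that there are a classical point $u\in\cB$ and an index $i$ with
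\begin{equation}\label{eq:almost}
\sigma_i(u)<2L^{-2},\qquad\|g'\|(u)\ge cL^{1/4}.
\end{equation}
If $z_n\notin Y$, take $u=z_n$. Otherwise, the maximum principle gives a boundary point $y$ of $Y$ with $|\Phi|(y)\ge|\Phi|(z_n)$. Then
\[\|g'\|(y)\ge cL^{1/2-4/q}\ge cL^{1/4}.\]
At the boundary point of $\cB$ we have $\|g'\|\le1/r$, by \eqref{eq:different}. So for large $n$ we must have $\sigma_i(y)=L^{-2}$ for some $i$. Any classical point of $\cB$ close to $y$ satisfies \eqref{eq:almost}.

By Lemma~\ref{lemma:large}(1), the function $G=g-\phi_i$ is analytic and bounded by $1$ on the open ball of radius $1/L$ about $u$. For large $n$ we have $|G'(u)|=|g'(u)|\ge cL^{1/4}$, and hence
\[|G(u)|<2L^{-2}<\big(|G'(u)|/L\big)^2.\]
Hensel's lemma gives a zero $u'$ of $G$ with $|G'(u')|=|G'(u)|$. This point is fixed by $f^k\circ g$. Its multiplier $g'(u')/\phi_i'(u')$ has absolute value at least $cL^{1/4}>1$.
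\end{proof}

\section{Families with an Inseparable Periodic Point}\label{sec:families}

Let $(f_t)$ be as in Theorem~\ref{theo:family}, and write $f=f_0$. We pass to an iterate and conjugate by a fixed M\"obius map. We may then assume that $f$ fixes $x_G$ with inseparable reduction, and that it has a repelling fixed point $\beta$ which lies in no critical orbit. Let $\beta(t)$ be the continuation of $\beta$ and let $\lambda(t)$ be its multiplier. Put
\[\Lambda=|\lambda(0)|>1,\qquad\kappa=\lambda'(0)/\lambda(0)\ne0.\]
After rescaling the parameter, for small $t$ and $t'$ we have
\begin{equation}\label{eq:slow}
\sigma(f_t(z),f_{t'}(z))\le|t-t'|\quad\text{for all classical }z.
\end{equation}

\subsection{Neighborhoods of the inseparable point}

\begin{lemma}\label{lemma:basis}
The point $x_G$ has a basis of neighborhoods $U$, each the complement of finitely many closed balls, such that the component $U_1$ of $f^{-1}(U)$ containing $x_G$ is contained in $U$.
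\end{lemma}
\begin{proof}
Every point of $\mathbb P^1(\overline{\mathbb F}_p)$ is preperiodic for the reduction $\bar f$. So every finite set of directions at $x_G$ lies in a finite forward invariant set $F$. For each $\xi\in F$ choose a segment issuing from $x_G$ in the direction $\xi$, and let $u_\xi(\e)$ be its point of depth $\e$. The complements $U$ of the sets $\bigcup_{\xi\in F}\cB(u_\xi(\e))$ form a basis of neighborhoods of $x_G$.

For small $\e$ we have $f(u_\xi(\e/\mu_\xi))=u_{\bar f(\xi)}(\e)$, where $\mu_\xi\ge1$ is the expansion factor in the direction $\xi$. The connected set $U_1$ contains $x_G$ and omits $u_\xi(\e/\mu_\xi)$. So it omits $\cB(u_\xi(\e))$.
\end{proof}

We have $0<\|f'\|(x_G)=|f'|(x_G)<1$. We call a neighborhood $U$ as in the lemma \emph{small} if the following conditions hold for some $\theta<1$:
\begin{itemize}
\item $\beta\notin\overline U$ and $U\cap f^{-1}(x_G)=\{x_G\}$;
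\item $|z|\le2$ and $|f|\le2$ on $U$;
\item on $U$, both $|f'|$ and $\|f'\|$ are bounded below by a positive constant and bounded above by $\theta$.
\end{itemize}
Small neighborhoods still form a basis. In the rest of this section, a \emph{ball} of $\PP$ means a set $\cB(w)$ with $w\ne x_G$ of type II.

\begin{lemma}\label{lemma:pullback}
Let $U$ be small and let $W_0\subseteq U$ be a ball.
\begin{enumerate}
\item If a component $U'$ of $f^{-k}(U)$ contains exactly one point of $f^{-k}(x_G)$, then it contains a ball that $f^k$ maps onto $W_0$.
\item There are balls $W_j\subseteq U$ with $f(W_{j+1})=W_j$, and the depths $h(\partial W_j)$ decrease to $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $O=U\setminus W_0$ is connected and contains $x_G$. Each component of $O'=U'\cap f^{-k}(O)$ maps onto $O$, so $O'$ is connected. Let $W$ be a component of $f^{-k}(W_0)$ in $U'$. It is a connected affinoid mapping onto $W_0$, and it does not contain the fixed point $x_G$. Each component of its complement meets $O'$, so there is only one. Thus $W$ is a ball, which proves (1).

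Applying (1) repeatedly with $U'=U_1$ gives the balls $W_j$. Write $h_j=h(\partial W_j)$. A lift of $[\partial W_j,x_G]$ starting at $\partial W_{j+1}$ stays in $U_1$, so it ends at $x_G$. There is $\e>0$ such that $\delta_f>0$ at all points of depth at most $\e$. By \eqref{eq:wild} we get $h_j\ge h_{j+1}+\min\{h_{j+1},\e\}$, and (2) follows.
\end{proof}

\subsection{Transversality}
Let $\cS$ be the set of iterated preimages of $\beta$. The orbits of its points avoid the critical points. So each $w\in\cS$ has an analytic continuation $w(t)$, defined for $t$ near $0$, as a preimage of $\beta(t)$. For $w\ne\infty$ let $V(w)=w'(0)$.

\begin{proposition}\label{prop:speed}
If $U$ is small, then $V$ is unbounded on $\cS\cap U$.
\end{proposition}

We will use the following result of Ax~\cite[Proposition~1]{Ax}. Let $F$ be a complete non-Archimedean field of characteristic $0$ and residual characteristic $p$. If all the conjugates over $F$ of an algebraic element $\alpha$ are within distance $\e$ of $\alpha$, then there is $a\in F$ with $|\alpha-a|\le|p|^{-p/(p-1)^2}\e$.

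\begin{lemma}\label{lemma:ax}
Suppose that $|V|\le C$ on $\cS\cap U$. Then for every $\eta\in\op{0,C}$ there are a rational function $R$ and a neighborhood $\Omega$ of $x_G$ such that $|R|\le2C$ on $\Omega$ and $|V-R|\le\eta$ on $\cS\cap\Omega$.
\end{lemma}
\begin{proof}
Let $U_m$ be the component of $f^{-m}(U)$ containing $x_G$. Then $f^j(U_m)\subseteq U$ for $0\le j\le m$. The rational function $u_m=\partial_tf_t^m|_{t=0}$ has no pole in $U_m$. For $z\in\cS\cap U_m$ we have $V(f^m(z))=(f^m)'(z)V(z)+u_m(z)$, and so
\begin{equation}\label{eq:past}
|V(f^m(z))-u_m(z)|\le C\theta^m.
\end{equation}

The map $f^m\colon U_m\to U$ is finite. Hence the polynomial
\[P(w,X)=\prod_{z\in U_m\cap f^{-m}(w)}(X-u_m(z)),\]
with factors repeated according to multiplicity, has coefficients that are analytic in $w\in U$. So does the monic polynomial $X^e+\sum_iq_i(w)X^{e-i}$ whose roots are the differences of the roots of $P(w,X)$. By \eqref{eq:past}, we have $|q_i|\le(C\theta^m)^i$ on $\cS\cap U$. By (F2) and (F3), $x_G$ is in the closure of $\cS$. So the same inequalities hold at $x_G$.

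Let $\mathcal H$ be the completion of $\C_p(z)$ for the Gauss norm. Composition with $f^m$ is an isometry of $\mathcal H$ onto a complete subfield $F$. The element $u_m\in\mathcal H$ is a root of $P(f^m,X)\in F[X]$. We have just seen that the roots of this polynomial are within $C\theta^m$ of each other. By Ax's result and the density of $\C_p(z)$ in $\mathcal H$, there is a rational function $R$ such that
\[|u_m-R\circ f^m|(x_G)<C'\theta^m,\]
where $C'\ge C$ does not depend on $m$.

This inequality persists on an open neighborhood $\Omega'\subseteq U_m$ of $x_G$. Put $\Omega=f^m(\Omega')$. By \eqref{eq:past}, we have $|V-R|\le C'\theta^m$ on $\cS\cap\Omega$. Take $m$ with $C'\theta^m\le\eta$. Then $|R|(x_G)\le C$ by continuity, and it remains to shrink $\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:speed}]
Suppose that $V$ is bounded on $\cS\cap U$. We will show that $\kappa=0$. In this proof distances are measured in the affine coordinate. For distinct points $s,s',w$ of $\cS\cap U$, put
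\[Q(s,w)=\frac{V(s)-V(w)}{s-w}=\partial_t\log\big(s(t)-w(t)\big)\Big|_{t=0},\]
\[\Theta(s,s',w)=Q(s,w)-Q(s',w).\]

Fix $w_0\in\cS\cap U$ and $a$ with $f^a(w_0)=\beta$. Choose a point of $\cS\setminus\{\beta\}$ very close to $\beta$. Pull its continuation back $i$ times by the inverse branch of $f_t$ that fixes $\beta(t)$. Then pull it back by the inverse branch of $f_t^a$ that sends $\beta(t)$ to $w_0(t)$. We obtain functions $s_i(t)$, analytic on a fixed ball about $t=0$. On this ball, $|s_i(t)-w_0(t)|$ is a constant multiple of $\Lambda^{-i}$, and
\[\frac{s_i(t)-w_0(t)}{s_{i+1}(t)-w_0(t)}\longrightarrow\lambda(t)\quad\text{uniformly.}\]
Write $s_i=s_i(0)$. By the Cauchy estimates,
\begin{equation}\label{eq:twist0}
Q(s_i,w_0)=O(1),\qquad\Theta(s_i,s_{i+1},w_0)\longrightarrow\kappa.
\end{equation}

Fix $r\in|\C_p^\times|$ so small that every ball of radius $r$ centered in $U$ lies in $U$, and $f$ is a similarity on it. We also require that the ball $W_0$ of radius $r$ about $w_0$ satisfies $f^a(W_0)\cap U=\varnothing$. Let $W_j$ be given by Lemma~\ref{lemma:pullback}, and choose classical points $w_j\in W_j$ with $f(w_{j+1})=w_j$. Since $|f'|<1$ on $U$, the ball $W_j$ contains the ball of radius $r$ about $w_j$.

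Every neighborhood $\Omega$ of $x_G$ contains $W_j$ for all large $j$. To see this, note that $W_j\cap W_{j'}=\varnothing$ for $j'\ge j+a$, because $f^{j+a}$ maps $W_{j'}$ into $U$ and $W_j$ out of $U$. Now let $u\ne x_G$. Since $h(\partial W_j)\to0$, for large $j$ the ball $W_j$ meets $\cB(u)$ only if it contains $u$. This happens for only finitely many $j$.

Put $\rho_{i,j}=|s_i-w_0|/|(f^j)'(w_j)|$. When $\rho_{i,j}\le r$, the point $s_i$ has a preimage $s_{i,j}$ under $f^j$ at distance $\rho_{i,j}$ from $w_j$. The distances between the successive images of these two points decrease. We claim that, uniformly in $i$ and $j$,
\begin{equation}\label{eq:twistj}
\Theta(s_{i,j},s_{i+1,j},w_j)=\Theta(s_i,s_{i+1},w_0)+O(\rho_{i,j}).
\end{equation}

To prove it, put $H_t(s,w)=(f_t(s)-f_t(w))/(s-w)$. For the pairs $(s,w)$ under consideration we have
\[Q(f(s),f(w))-Q(s,w)=\frac{\partial_tH+V(s)\,\partial_sH+V(w)\,\partial_wH}{H}(s,w),\]
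evaluated at $t=0$. For $w\in U$ and $|s-w|\le r$, the functions $1/H$, $\partial_tH$, $\partial_sH$ and $\partial_wH$ are uniformly bounded and uniformly Lipschitz in $s$. So the right-hand side is bounded. By \eqref{eq:twist0} and the ultrametric inequality, $Q$ is uniformly bounded on all these pairs. That is, $V(s)=V(w)+O(|s-w|)$. Hence the right-hand side differs by $O(|s-w|)$ from a quantity that depends only on $w$. This quantity cancels in $\Theta$, and the ultrametric inequality gives \eqref{eq:twistj}.

Finally, let $\rho\le r$ be small and apply Lemma~\ref{lemma:ax} with $\eta=\rho^2$. For large $j$, choose $i$ with $\rho/\Lambda<\rho_{i,j}\le\rho$. Note that $i\to+\infty$ as $j\to+\infty$. The function $R$ is bounded by $2C$ on the ball of radius $r$ about $w_j$. So for $s=s_{i,j}$ and for $s=s_{i+1,j}$,
\[Q(s,w_j)=\frac{R(s)-R(w_j)}{s-w_j}+O(\eta/\rho)=R'(w_j)+O(\rho),\]
with constants that do not depend on $\rho$ or $j$. Thus the left-hand side of \eqref{eq:twistj} is $O(\rho)$. Letting $j\to+\infty$ and using \eqref{eq:twist0}, we get $\kappa=O(\rho)$. Since $\rho$ is arbitrary, $\kappa=0$, which is a contradiction.
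\end{proof}

\subsection{Proof of Theorem~\ref{theo:family}}
We use the chordal metric, and we identify a ball with its set of classical points. Let $\Gamma\ge1$ be a Lipschitz constant of $f$. We make the following choices, in order.
\begin{enumerate}
\item Choose a ball $B=D(\beta,r)$, with $r\in|\C_p^\times|$, on which $f_t$ is a similarity of ratio $\Lambda$ for all small $t$.
\item By (F2), choose $b\ge1$ and $y\in f^{-b}(x_G)$ with $y\prec\partial B$. Choose a small neighborhood $U$ such that the component $U'$ of $f^{-b}(U)$ containing $y$ lies in $B$ and contains no other point of $f^{-b}(x_G)$. We also require $\|f'\|$ to be bounded below on $f^i(U')$ for $0\le i<b$.
\item By Proposition~\ref{prop:speed}, choose $w\in\cS\cap U$ with $|V(w)|>4$, and choose $a$ with $f^a(w)=\beta$. There is $\nu>1$ such that $\sigma(w(t),w(t'))=\nu|t-t'|$ for small $t$ and $t'$. Put $\tau=\|(f^a)'\|(w)$.
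\item Choose $c>0$ such that $X=\{\|f'\|\ge c\}$ contains $B$, $U$, the sets $f^i(U')$ and the orbit of $w$. Let $r_0$ be given by Lemma~\ref{lemma:similarity}.
\item Choose a ball $W\subseteq U$ containing $w$. By Lemma~\ref{lemma:pullback}, for every $m\ge1$ there are balls $W^0,\dots,W^{b+m}=W$ with $f(W^i)=W^{i+1}$, with $W^0\subseteq U'$, and with $W^i\subseteq U$ for $i\ge b$. They lie in $X$, and their radii are at least $\varrho=\Gamma^{-b}\,e^{-h(\partial W)}$.
\end{enumerate}

Let $\Delta$ be any sufficiently small ball about $t=0$. For $t\in\Delta$ the statements above hold, and moreover $\nu|t|<\varrho$ and $\sigma(\beta(t),\beta)<r$. There is also $r_1>0$ such that, for $t\in\Delta$, the first $a$ iterates of $D(w(t),r_1)$ lie in $X$ and $f_t^a$ is a similarity of ratio $\tau$ on this ball. We will find the required parameter in $\Delta$. Put
\[z_n(t)=f_t^n(w),\]
where $w=w(0)$ does not depend on $t$.

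\smallskip
\emph{Expansion.} Suppose that for some $n$, $t_*$ and $\e\le r_1/\nu$ we have
\begin{equation}\label{eq:landing}
\sigma(z_n(t),w(t))=\nu|t-t_*|\quad\text{whenever }|t-t_*|\le\e.
\end{equation}
Let $M$ be such that $\e_M=r/(\nu\tau\Lambda^M)\le\e$, and put $\Delta'=\{|t-t_*|\le\e_M\}$. For $t\in\Delta'$ and $0\le j\le M$,
\begin{equation}\label{eq:expansion}
\sigma(z_{n+a+j}(t),\beta(t))=\nu\tau\Lambda^j|t-t_*|\le r\Lambda^{j-M}.
\end{equation}
Hence $z_n(t),\dots,z_{n+a+M}(t)$ lie in $X$, and $z_{n+a+M}$ maps $\Delta'$ onto $B$.

Condition \eqref{eq:landing} holds for $n=0$ and $t_*=0$. This gives a closed ball $\Delta_0\subseteq\Delta$ and a time $n_0$ such that $z_{n_0}(\Delta_0)=B$.

\smallskip
\emph{Contraction.} Suppose that $z_{n_k}$ maps a closed ball $\Delta_k$ onto $B$. Let $m\ge1$, to be chosen below, and put $n=n_k+b+m$. Some closed ball $\Delta''\subseteq\Delta_k$ is mapped by $z_{n_k}$ onto $W^0$.

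An analytic map from a closed ball onto a ball remains onto after a perturbation smaller than the radius of the image. By \eqref{eq:slow} and induction on $i$, it follows that $z_{n_k+i}$ maps $\Delta''$ onto $W^i$. Since $\sigma(w(t),w)<\varrho$, the same principle gives $t_*\in\Delta''$ with $z_n(t_*)=w(t_*)$.

Let $L\ge1$ be a Lipschitz constant of $z_{n_k}$ on $\Delta_k$. Let $\e$ be the minimum of $r_0/(L\Gamma^b)$, of $r_1/\nu$ and of the radius of $\Delta_k$. It does not depend on $m$. Take $t$ with $|t-t_*|\le\e$, and put $e_j=\sigma(z_j(t),z_j(t_*))$. As long as $e_j\le r_0$, Lemma~\ref{lemma:similarity} and \eqref{eq:slow} give
\[e_{j+1}\le\max\big\{\|f'\|(z_j(t_*))\,e_j,\ |t-t_*|\big\}.\]
By induction, $e_j\le r_0$ for $n_k\le j\le n$, and
\[e_n\le\max\{L\Gamma^b\theta^m,1\}\,|t-t_*|.\]

Now choose $M\ge k$ with $\e_M\le\e$. Then choose $m$ so large that
\[L\,\Gamma^{a+b+M}\theta^m\le1.\]
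We get $e_n\le|t-t_*|$, and \eqref{eq:landing} follows because $\nu>1$. The expansion step gives a ball $\Delta_{k+1}\subseteq\Delta_k$ of radius $\e_M$, and a time $n_{k+1}=n+a+M$, such that $z_{n_{k+1}}(\Delta_{k+1})=B$.

For $t\in\Delta_{k+1}$, the orbit lies in $X$ between the times $n_k$ and $n_{k+1}$. The product of the spherical derivatives of $f_t$ over this whole block is at most $1$. Over any initial part of the block it is at most $\Gamma^b$. By \eqref{eq:expansion}, the orbit comes within $r\Lambda^{-k}$ of $\beta(t)$.

\smallskip
\emph{Conclusion.} The radii of the nested balls $\Delta_k$ tend to $0$, so they have a common point $t$. The orbit of $w$ under $f_t$ stays in $X$, and $\|(f_t^n)'\|(w)$ is bounded. By Lemma~\ref{lemma:similarity}, the iterates of $f_t$ are uniformly Lipschitz on a ball about $w$. So $w$ belongs to a Fatou component of $f_t$.

The orbit of $w$ accumulates at the classical Julia point $\beta(t)$. It therefore does not converge to an attracting cycle. By (F4), it does not enter a cycle of indifferent components either. Hence the component of $w$ is wandering.\qed

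\section{Proof of Theorem~\ref{theo:main} and Corollary~\ref{cor:nowandering}}\label{sec:proof}

The next lemma is a form of the perturbation argument of~\cite{Tr}.

\begin{lemma}\label{lemma:unbounded}
If $f$ has a wandering Fatou component, then some point of $\Jf\cap\HH$ has an unbounded forward orbit.
\end{lemma}
\begin{proof}
By (F5), there are pairwise disjoint Fatou components $O_n=f^n(O_0)$ that are open balls not containing $x_G$. Their boundary points $x_n$ form an orbit in $\Jf\cap\HH$. Suppose that $h(x_n)\le H$ for all $n$, so that every $O_n$ has radius at least $e^{-H}$.

Choose a finite extension $F$ of $\Q_p$, a point $z\in O_0\cap\mathbb P^1(F)$, and a map $g\in F(z)$ with $\sigma(f,g)<e^{-H}$ at every classical point. By induction, $g^n(z)\in O_n$ for all $n$. These points are at mutual distance at least $e^{-H}$, which contradicts the compactness of $\mathbb P^1(F)$.
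\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $f\in\cW$. By Lemma~\ref{lemma:unbounded} and Theorem~\ref{theo:bounded}, the map $f$ has an inseparable periodic point. By Proposition~\ref{prop:attracting}, it has infinitely many attracting cycles. By Lemma~\ref{lemma:unbounded} and Proposition~\ref{prop:repelling}, it has a repelling cycle. Thus $\cW\subseteq\cN$.

Repelling cycles persist under small perturbations. So do inseparable periodic points, since a small perturbation does not change the reduction of a given iterate at a given type II fixed point. Hence $\cN$ is open, by Proposition~\ref{prop:attracting}.

Now let $f\in\cN$. By B\'ezivin's theorem~\cite{Bz}, $f$ has infinitely many repelling cycles. Choose $2d-1$ of them, and let $\beta$ be a point of period $n$ in one of them. The variety
\[\{(g,z)\in\cR\times\mathbb P^1\mid g^n(z)=z\}\]
is finite over $\cR$, and it is \'etale over $\cR$ at $(f,\beta)$. So its irreducible component through that point maps onto $\cR$. The multiplier is not constant on this component, because $z^d$ has no repelling cycle. Its differential is therefore nonzero on a dense open subset of a neighborhood of $f$.

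It follows that arbitrarily close to $f$ there is a map $f_0\in\cN$ at which all the $2d-1$ multipliers have nonzero differential. Since $f_0$ has at most $2d-2$ critical points, one of these cycles meets no critical orbit. Take a line in $\cR$ through $f_0$ along which the multiplier of this cycle has nonzero derivative. Theorem~\ref{theo:family} gives $f_0\in\overline{\cW}$. Hence $f\in\overline{\cW}$.
\end{proof}

Corollary~\ref{cor:nowandering} is contained in the inclusion $\cW\subseteq\cN$.

\begin{remark}\label{rem:degrees}
If $d<p$, no tangent map of $f$ is inseparable, so $\cN$ and $\cW$ are empty. The polynomial $z^p+pz^{p+1}$ fixes $x_G$ with reduction $z^p$, and it has a repelling fixed point close to $-1/p$. Both properties persist when a small multiple of $z^d$ is added. So $\cN$ is nonempty for every $d>p$, for polynomials as well as for rational maps.
\end{remark}

\end{document}
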